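# Non-quadratic APN polynomials of small degree are Kasami functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the exceptional APN conjecture of Aubry, McGuire and Rodier for every non-quadratic polynomial. More precisely, an APN function on $\mathbb F_{2^n}$ given by a polynomial of degree at most $2^{n/4-1}$ is quadratic or EA-equivalent to a Kasami function. In particular, for even $n$ there is no APN permutation in this range of degrees.

## 1. Introduction

A function $f$ on $\mathbb F_{2^n}$ is *APN* if $f(x+a)+f(x)=b$ has at most two solutions whenever $a\ne0$. The Big APN Problem asks for an APN permutation with $n>6$ even. Chase and Lisoněk [CL] showed that Kim-type functions, modelled on the example with $n=6$, yield only Gold functions over larger fields. Göloğlu [Gö] extended this to $(q,q)$-biprojective functions.

These results treat one shape of formula at a time. The general question is which formulas can remain APN as the field grows. For polynomials the expected answer is the following.

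**Conjecture** (Aubry–McGuire–Rodier [AMR]). A polynomial that is APN on infinitely many extensions of its field of definition is equivalent to a Gold monomial $x^{2^k+1}$ or a Kasami monomial $x^{4^k-2^k+1}$.

**Previous results.** The conjecture is known in the following cases:

- monomials (Hernando–McGuire [HM]);
- odd degrees that are not Gold or Kasami exponents, and degrees $2e$ with $e$ odd when a term of odd degree is present [AMR];
- degrees $4e$ with $e\equiv3\pmod 4$ (Rodier and Caullery; see [Cau]);
- some further even degrees, under conditions on the coefficients, for example [AIH].

Agrinsoni, Janwa and Delgado have published a resolution of the Gold-degree case and partial results for Kasami degrees [AJD]. To my knowledge, Kasami degrees and most even degrees have remained open.

**New results.** Let $q$ be a power of 2. The *weight* of an integer is the number of ones in its binary expansion. A polynomial is *quadratic* if all its exponents have weight at most 2. Call $f\in\mathbb F_q[x]$ *of Kasami type* if
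$$f=L_1\big((L_2(x)+c)^{r^2-r+1}\big)+L_3(x)+c',\qquad r=2^k\ge4,$$
with additive $L_i\in\mathbb F_q[x]$ and $c,c'\in\mathbb F_q$.

**Theorem 1.** *Let $f\in\mathbb F_q[x]$ be neither quadratic nor of Kasami type. Then*
$$\Phi_f=f(x)+f(y)+f(z)+f(x+y+z)$$
*has an absolutely irreducible factor over $\mathbb F_q$ other than $x+y$, $x+z$, $y+z$. Consequently $f$ is not APN on any $\mathbb F_Q\supseteq\mathbb F_q$ with $Q\ge16(\deg f)^4$.*

**Corollary 2.** *An APN polynomial on $\mathbb F_{2^n}$ of degree at most $2^{n/4-1}$ is quadratic or EA-equivalent to a Kasami function. In particular, the conjecture holds for all non-quadratic polynomials.*

**Corollary 3.** *For even $n$, no APN permutation of $\mathbb F_{2^n}$ is EA-equivalent to a polynomial of degree at most $2^{n/4-1}$.*

I do not prove the conjecture for quadratic polynomials. In view of [AJD], what remains of it is the case of quadratic polynomials of even degree. The Big APN Problem remains open for larger degrees.

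**Method.** We study the monodromy of the Walsh transform of a component of $f$. Using the classification of finite simple groups, we show that the fourth moment is too large for an APN function unless the group is essentially $\mathrm{PSU}_3(2^k)$. We then recover $f$ from this group by stable reduction.

The sheaves involved were studied by Šuch [Šu]. Rojas-León [RL] related their fourth moments to the reducibility of $\Phi_f$ for monomials. Playing ramification against minimal character degrees follows Katz and Tiep [KT], and local systems with group $\mathrm{PSU}_3$ appear in Gross [Gr].

## 2. Periods of the components

Write $\mathbb F=\overline{\mathbb F}_2$. Over an algebraically closed field of characteristic 2, write $P\equiv P_1$ if $P+P_1=h^2+h$ for a polynomial $h$. Each class contains a unique *reduced* polynomial, meaning one with only odd exponents. Write $P\sim P_1$ if the reduced forms differ by a linear term. For $f=\sum f_jx^j$, the reduced form of $bf$ is
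$$g_b=\sum_{e\text{ odd}}\gamma_e(b)x^e,\qquad \gamma_e(b)=\sum_i(f_{2^ie}\,b)^{2^{-i}}.$$
Each $\gamma_e$ is additive in $b$.

Let $P=cx^e+\cdots$ be reduced of degree $e\ge3$, and let $M$ be monic, separable and additive of degree $2^s$. Since $(P\circ M)'=M'(0)P'(M)$,
$$\text{the reduced form of }P\circ M\text{ has leading term }cM'(0)\,x^{2^s(e-1)+1}.\tag{1}$$
In particular, composition with $M$ is injective on $\sim$-classes.

Let $S(g)=\{c: g(x+c)\equiv g(x)\}$, a Zariski-closed additive group. Call $g$ *split* if $S(g)$ is finite and $g\equiv g_1\circ L$ for some $g_1$, where $L=\prod_{c\in S(g)}(x+c)$. Then $S(g_1)=0$.

Below, "almost all" means all but finitely many. By Chevalley's theorem, a first-order property of $b$ over $\mathbb F$ holds for infinitely many $b\in\mathbb F$ if and only if it holds for almost all, if and only if it holds for transcendental $b$. We apply this to the existence of polynomials of bounded degree.

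**Lemma 4.** *If $f$ is not quadratic, then $g_b$ is split for almost all $b\in\mathbb F$.*

*Proof.* Take $b$ transcendental and put $g=g_b$. Give $\overline{\mathbb F(b)}$ an absolute value with $|b|<1$. We first show that $|c|\le1$ for all $c\in S(g)$.

Suppose $|c|>1$, and take logarithms to base $|c|$. Let $w\ge3$ be the largest weight of an exponent of $g$. For each exponent $e$ of weight $w$, put $\mu_e=\log|\gamma_ec^e|=e-\beta_e$. The $\beta_e$ are positive and their ratios are powers of 2. Hence
$$e>e',\ \mu_e=\mu_{e'}\quad\Longrightarrow\quad \beta_{e'}\le\beta_e-\beta_{e'}=e-e'.\tag{2}$$

Let $j$ be odd of weight $w-1$. The coefficient of $x^j$ in the reduced form of $g(cx+c)+g(cx)$ is $\sum(\gamma_ec^e)^{2^{-a}}$. The sum is over pairs $(e,a)$ such that $2^aj$ arises from $e$ by deleting one nonzero binary digit. This coefficient vanishes, so the maximum of $2^{-a}\mu_e$ over these pairs is attained at least twice.

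Obtain $j$ by deleting a middle digit from the largest exponent of weight $w$. Then only $a=0$ occurs. We find $e>e'$ with the same top digit and $\mu_e=\mu_{e'}$, so $\beta_{e'}<e'$ by (2). Thus $\mu=\max\mu_e$ is positive.

Let $\mathcal E=\{e:\mu_e=\mu\}$. Since $\mu>0$, any nonzero digit of any $e\in\mathcal E$, other than the last, can be moved to give another element of $\mathcal E$. Let $e_1=\max\mathcal E$ have top digit $2^J$. Moving a middle digit gives $e_2\in\mathcal E$ with top digit $2^J$ and $0<e_1-e_2<2^{J-1}$. So $\beta_{e_2}<2^{J-1}$. The top digit of $e_2$ can only move down, giving $e_3\in\mathcal E$ with $e_2-e_3\ge2^{J-1}$. Then $\beta_{e_3}<0$, a contradiction.

Thus $S(g)$ is bounded, hence finite. For $c\in S(g)$, the polynomial $g(x+c)+g(x)$ has Gauss norm less than 1. It therefore equals $h_c^2+h_c$ for a unique $h_c$ of norm less than 1. By uniqueness, the maps $(x,y)\mapsto(x+c,y+h_c(x))$ define an action of $S(g)$ on the étale double cover $y^2+y=g(x)$. So this cover descends along $L$. ∎

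## 3. Monodromy

Fix an odd prime $\ell$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\mathcal L_P$ be the Artin–Schreier sheaf of $P$. Let $g\in\mathbb F_Q[x]$ be reduced of degree $d=N+1\ge3$, and put
$$W_g(a)=\sum_{x\in\mathbb F_Q}(-1)^{\mathrm{Tr}(g(x)+ax)}.$$

Let $V=V_g$ be the Fourier transform of $\mathcal L_g$, twisted to have weight 0. We use the following standard facts [De, Ka, La].

- $V$ is lisse of rank $N$ on the $a$-line. Its stalk is $H^1$ of the curve $y^2+y=g(x)+ax$, so it is symplectic. Its Frobenius traces are $-W_g(a)/\sqrt Q$.
- The inertia group $I$ at infinity acts irreducibly, with all slopes equal to $d/N$.
- Geometrically, $V_{g(x+c)}\cong V_g\otimes\mathcal L_{ca}$, and $V_g\cong V_h$ if and only if $g\equiv h$.
- The geometric monodromy group $G\subseteq\mathrm{Sp}_N$ has semisimple identity component.
- A lisse sheaf $\rho$ on $\mathbb A^1$ has $\chi_c(\rho)=\operatorname{rank}\rho-\mathrm{Sw}(\rho)$, where $\mathrm{Sw}$ is the Swan conductor at infinity.

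Integrating out $a$ gives, geometrically,
$$R\Gamma_c(\mathbb A^1,V^{\otimes j})[-j]\cong R\Gamma_c\big(\{x_1+\dots+x_j=0\},\mathcal L_{\sum g(x_i)}\big)[-2].\tag{3}$$
The case $j=2$ shows that
$$H^*_c(\mathbb A^1,\mathrm{End}^0V)=0,\qquad \mathrm{Sw}(V\otimes V)=N^2-1,\tag{4}$$
where $\mathrm{End}^0$ denotes the endomorphisms of trace zero.

**Lemma 5.** *Every irreducible representation $\rho$ of $G$ of dimension less than $N$ is some $\mathcal L_{ca}$. If $G$ is finite, this also holds in every odd characteristic.*

*Proof.* All slopes of $\rho$ are at most $1+1/N$. Suppose the part with slopes greater than 1 has dimension $m>0$. Its Swan conductor exceeds $m$ by a positive integer that is at most $m/N$, so $m\ge N$. Hence all slopes of $\rho$ are at most 1, and $\chi_c(\rho\otimes\mathcal L_{ca})\ge0$ for all $c$.

If $\rho$ is no $\mathcal L_{ca}$, these twists have $H^0_c=H^2_c=0$, and so have no cohomology at all. Then the Fourier transform of $\rho$ vanishes, which is impossible. ∎

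**Proposition 6.** *Suppose $g$ is not quadratic and $S(g)=0$. Then $G$ has a normal subgroup $E$, irreducible on $V$, of one of the following kinds:*

1. *$E=G^\circ$ is an almost simple algebraic group;*
2. *$E=\mathrm{PSU}_m(r)$, with $m$ odd, $r$ even, $(m,r)\ne(3,2)$, and $N=(r^m-r)/(r+1)$;*
3. *$E=2.G_2(4)$ and $N=12$.*

*In cases 2 and 3, $V$ is the only irreducible representation of $E$ of its dimension.*

*Proof.* Note that $N\ge6$ is even.

**Reduction to a quasisimple group.** Since $S(g)=0$, no $\mathcal L_{ca}$ occurs in $\mathrm{End}^0V$. By Lemma 5, its nonzero subrepresentations have dimension at least $N$. A system of imprimitivity with $t>1$ blocks would give one of dimension $t-1<N$. A projective tensor decomposition with smaller factor of dimension $t>1$ would give one of dimension $t^2-1<N$. By Clifford theory, every closed normal subgroup of $G$ is therefore irreducible or contained in $\{\pm1\}$.

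Suppose $G$ is finite and $G/Z(G)$ has an abelian minimal normal subgroup. Its nonidentity elements then span $N^2-1$ lines with direct sum $\mathrm{End}^0V$. Some $G$-orbit of lines has odd size $t$. The corresponding summand is $\pi_*\chi$, where $\pi:Y\to\mathbb A^1$ is connected and étale of degree $t$, and $\chi$ takes values $\pm1$. By (4), $\chi$ is nontrivial and
$$2-2\,\mathrm{genus}(Y)=\sum_{\text{punctures }p}(1+\mathrm{Sw}_p\chi).$$
So $Y$ has genus 0. With two punctures, $\chi$ would be tame of order 2, hence unramified on $\mathbb P^1$, hence trivial. Thus $Y=\mathbb A^1$, and $\pi$ is a polynomial of odd degree whose derivative has no zero. This forces $t=1$, a contradiction.

Hence $G$ has an irreducible normal subgroup $E$ that is a central product of $t$ conjugate quasisimple groups, finite or algebraic. Here $t<N$, so Lemma 5 applied to the permutation representation shows that $t$ is a power of 2. The tensor factors of $V$ have a common Frobenius–Schur indicator $\epsilon$, and $\epsilon^t=-1$. So $t=1$. If $G$ is infinite, we take $E$ inside $G^\circ$ and obtain case 1.

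**The finite case.** Now the curves $y^2+y=g+ax$ are supersingular. There is no supersingular hyperelliptic curve of genus 3 in characteristic 2 [SZ], so $N\ge8$. Put $\bar E=E/Z(E)$. We have $|Z(E)|\le2$ and $G/Z(G)\subseteq\mathrm{Aut}(\bar E)$. By Lemma 5, cyclic quotients of $G$ have order at most 2, and:

(∗) *Every representation of $G$ in characteristic $\ne2$ that is nontrivial on $E$ has dimension at least $N$.*

We go through the simple groups, using [At] and the tables of smallest character degrees in [TZ, Lü]. A group with several descriptions is treated under the first applicable heading.

*Alternating groups $A_m$, $m\ne6$.* By (∗), $8\le N\le m-1$. The only candidates for $V$ are the deleted permutation module and the 8-dimensional modules of $2.A_9$. These are orthogonal.

*Sporadic groups and the Tits group.* By (∗), $N$ is at most twice the smallest nontrivial degree of $E$. By [At], the only faithful symplectic candidate is the character of degree 220 of $2.\mathrm{Suz}$. It is excluded because $\mathrm{Suz}.2$ has a character of degree 143.

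*Lie type, odd characteristic.* Let $D$ be the dimension of the adjoint algebraic group. A normal subgroup of $G$ with cyclic quotient acts on its Lie algebra, so $N\le2D$. The minimal degrees leave only
$$L_3(3),\ L_4(3),\ U_3(3),\ U_4(3),\ S_4(3),\ S_4(5),\ S_6(3),\ S_8(3),\ O_7(3),\ G_2(3).$$
Except for $G_2(3)$, all automorphisms of these groups are algebraic, so $N\le D$. The respective bounds are $8,15,8,15,10,10,21,36,21,28$. None of these groups or their double covers has a symplectic irreducible character of degree between 8 and its bound.

*Lie type, characteristic 2, with $Z(E)=1$.* The groups $\mathrm{SL}_2(r)$ have no symplectic characters. The Suzuki and Ree groups have cyclic outer automorphism group of odd order. So $G\subseteq\pm E$ and $V$ has the smallest nontrivial degree, but those characters are not real.

For the remaining groups we use two facts.

- A unipotent character extends to its stabilizer in $\mathrm{Aut}(E)$ [Ma].
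- Rational-valued unipotent characters of split groups [Lu], and principal series unipotent characters of the remaining twisted groups [BC], are orthogonal.

For $\mathrm{PSU}_m(r)$ with $m$ even, (∗) bounds $N$ by $(r^m+r)/(r+1)$. There is just one character of this degree, and it is unipotent in the principal series. The smaller characters have odd degree. So this case is excluded.

Every other group has a unique nontrivial character $\chi$ of smallest degree. For $G_2(r)$, and for $\Omega^+_{2m}(2)$ with $m\ge5$, it has odd degree and $\mathrm{Out}(E)$ is cyclic. Otherwise it is unipotent. So $\chi$ extends to $\mathrm{Aut}(E)$, and (∗) shows that $V$ affords $\chi$. By the facts above, $\chi$ can be symplectic only in case 2.

*Lie type, characteristic 2, with $|Z(E)|=2$.* Here $\bar E$ is one of
$$L_3(4),\ U_6(2),\ S_6(2),\ O_8^+(2),\ Sz(8),\ G_2(4),\ F_4(2),\ {}^2E_6(2).$$
The characters of $\bar E$ just used bound $N$ by $20,22,7,28,14,65,833,1938$ respectively. The faithful characters within these bounds have degree 10 for $2.L_3(4)$, 8 for $2.O_8^+(2)$, 52 for $2.F_4(2)$, and 12 for $2.G_2(4)$. Only the last is symplectic. ∎

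## 4. The fourth moment

Put $M_4(g)=Q^{-3}\sum_{a\in\mathbb F_Q}W_g(a)^4$.

**Proposition 7.** *Let $g\in\mathbb F_Q[x]$ be reduced, non-quadratic and split, with $g\equiv g_1\circ L$. Unless the group $E$ of $g_1$ is $\mathrm{PSU}_3(r)$,*
$$M_4(g)\ge3-O(Q^{-1/2}),$$
*with a constant depending only on $\deg g$.*

*Proof.* We have $L\in\mathbb F_Q[x]$. By (1), the nonlinear part of the reduced form of $g_1$ is unique, so it is defined over $\mathbb F_Q$. Linear terms affect neither $M_4$ nor $E$. We may therefore assume that $g_1\in\mathbb F_Q[x]$ is reduced.

Let $L^*$ be the adjoint of $L$, defined by $zL(x)\equiv L^*(z)x$. Fourier inversion gives
$$W_g(a)=\sum_{z\in\mathbb F_Q,\ L^*(z)=a}W_{g_1}(z).$$
Let $A$ be the kernel of $L^*$ on $\mathbb F_Q$. Then $W_g$ is supported on at most $Q/|A|$ points. Parseval and Cauchy–Schwarz give $M_4(g)\ge|A|$, so we may assume $|A|\le2$.

Put $V=V_{g_1}$ and $\mathcal U=\bigoplus_{\alpha\in A}V_{g_1+\alpha x}$. By the trace formula and Deligne's theorem,
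$$|A|\,M_4(g)=m(\mathcal U)+O(Q^{-1/2}),$$
where $m(\mathcal U)$ is the trace of Frobenius on the geometric invariants of $\mathcal U^{\otimes4}$. The error is uniform because ranks and slopes are bounded.

Let $H$ be the last term of the derived series of the geometric monodromy group of $\mathcal U$. It projects onto $E$ in each summand. It has finite index in the arithmetic monodromy group, because its centralizer there and $\mathrm{Out}(H)$ are finite. Hence $m(\mathcal U)$ is an average, over elements $\tau$ of the Frobenius coset, of
$$\operatorname{tr}\big(\tau\mid\mathrm{End}_H(\mathcal U\otimes\mathcal U)\big)=\sum_\rho|\operatorname{tr}(\tau\mid M_\rho)|^2.\tag{5}$$
Here $\rho$ runs over the $\tau$-stable irreducible representations of $H$. The element $\tau$ acts projectively on the multiplicity space $M_\rho$, and we normalize this action to have finite order. A stable constituent of multiplicity one contributes 1.

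**Case $|A|=1$.** Here $H=E$. Besides the trivial representation, we need two stable constituents of $V\otimes V$ of multiplicity one.

Suppose $E$ is algebraic and $V$ has highest weight $\lambda$. Then $\tau$ induces a diagram automorphism fixing $\lambda$. It has order at most 2, since $D_4$ has no symplectic irreducible representations. As $V$ is symplectic, $\lambda$ has odd pairing with the sum of the positive coroots. So some fixed node $i$ has $\lambda_i>0$. The constituents of highest weights $2\lambda$ and $2\lambda-\alpha_i$ are stable and have multiplicity one. They are nontrivial because $N>2$.

For $E=2.G_2(4)$, the constituents of $V\otimes V$ have degrees $1$, $65$ and $78$.

For $E=\mathrm{PSU}_m(r)$ with $m\ge5$, we use a dual pair as in [LOST]. The Weil character of $\mathrm{GU}_m(r)$ is $\omega_m(h)=(-1)^m(-r)^{\dim\ker(h-1)}$ [Gé], and $V$ is the part fixed by the centre. Restrict $\omega_{2m}$ to $\mathrm{SU}_m\times\mathrm{GU}_2$. Then $V\otimes V$ is the part fixed by the diagonal torus $T\subset\mathrm{GU}_2$.

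On $\mathrm{SU}_m$, the character $\omega_{2m}$ is the permutation character on vectors. By Witt's theorem there are $r+1$ orbits on vectors and $r^4+r(r^2+1)+1$ orbits on pairs. So the complement $\omega'$ of the $\mathrm{SU}_m$-invariants satisfies
$$\dim\mathrm{End}_{\mathrm{SU}_m}(\omega')=r^4+r^3+r+1-(r+1)^2=|\mathrm{GU}_2(r)|.$$
On nonidentity elements of $\mathrm{GU}_2$ we have $|\omega_{2m}|\le r^m$, and $|\mathrm{GU}_2|\le\frac34r^m$. Thus each irreducible $\alpha$ of $\mathrm{GU}_2$ occurs in $\omega_{2m}$ at least $r^m/3>r+1$ times, and so occurs in $\omega'$. The endomorphism algebra is therefore $\mathbb C[\mathrm{GU}_2]$. Hence $\omega'=\bigoplus D_\alpha\otimes\alpha$, with the $D_\alpha$ irreducible and distinct.

The multiplicity of $D_\alpha$ in $V\otimes V$ is $\dim\alpha^T$. If $\alpha$ is invariant under field automorphisms, then $D_\alpha$ is invariant under $\mathrm{Aut}(E)$. Take $\alpha$ to be trivial, or the character of $\mathrm{PGU}_2(r)\cong\mathrm{SL}_2(r)$ of degree $r\pm1$ attached to a torus character of order 3. Both are invariant and have $\dim\alpha^T=1$.

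**Case $A=\{0,\alpha\}$.** Put $V'=V_{g_1+\alpha x}$, a translate of $V$. We must show that (5) is at least 6.

Suppose $V\cong V'$ on $H$. Then they differ geometrically by a character of slope less than 2, which is some $\mathcal L_{ca}$. So $g_1(x+c)\equiv g_1(x)+\alpha x$. Since $\alpha L(x)\equiv0$, composing with $L$ gives $L^{-1}(c)\subseteq S(g)$. Then $c=0$ and $\alpha=0$, a contradiction. Hence the trivial representation has multiplicity two in $\mathcal U\otimes\mathcal U$, and it contributes 4.

By Goursat's lemma, $H=E\times E$ or $H$ is quasisimple. In the first case, $V\otimes V'$ contributes another 4. In the second, the uniqueness in Proposition 6 forces $E$ to be algebraic. Then $V$ and $V'$ have distinct highest weights $\lambda,\lambda'$ of equal length. The constituents of highest weights $2\lambda$ and $2\lambda'$ each contribute 1. ∎

## 5. The group PSU₃ determines the polynomial

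**Proposition 8.** *In Proposition 6, suppose $E=\mathrm{PSU}_3(r)$ with $r=2^k\ge4$, so that $d=r^2-r+1$. Then $g\sim\lambda(x+\mu)^d$ for some $\lambda,\mu\in\mathbb F$.*

### Step 1. Inertia

The group $G/E$ has an abelian normal subgroup of index at most $2k<N$. By Lemma 5, all its irreducible representations are of the form $\mathcal L_{ca}$. So $G/E$ is an elementary abelian 2-group, and the upper ramification group $I^{>1}$ maps into $E$. The image of $G$ in $\mathrm{Out}(E)$ has order at most 2.

Distinct Sylow 2-subgroups of $E$ meet trivially. Such a subgroup $U$ has centre and Frattini subgroup $Z\cong\mathbb F_r$, with $U/Z\cong\mathbb F_{r^2}$. The preimage of an $\mathbb F_r$-line of $U/Z$ is abelian. A torus normalizing $U$ acts faithfully on $U/Z$ by scalars. Finally,
$$V|_U=\bigoplus_{\chi\ne1}V_\chi,$$
summed over the nontrivial characters of $Z$, where $V_\chi$ is the unique irreducible representation with central character $\chi$. It has dimension $r$.

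Write the image of $I$ in $\mathrm{Aut}(E)$ as $P\rtimes C$, where $P$ is the image of wild inertia and $C\subset E$ is cyclic of odd order. Since $I$ is irreducible, $P\cap E\neq1$. So $I$ normalizes the unique $U$ containing $P\cap E$.

The group $I$ permutes the $r-1$ summands $V_\chi$ transitively. As $r-1$ is odd, $P$ fixes each of them. So $C$ is transitive, and hence contains the scalars $\mathbb F_r^*$. By Clifford theory, wild inertia is irreducible on $V_\chi$. Since $r>2$, the group $P\cap E$ is nonabelian. Its image in $U/Z$ is an $\mathbb F_r$-subspace, so $P\cap E=U$.

For $\chi\neq\chi'$, the restriction of $V_\chi\otimes V_{\chi'}$ to $U$ is $rV_{\chi\chi'}$, so all its slopes are $d/N$. Together these summands have Swan conductor $dh$, where $h=r(r-2)$. Each $V_\chi\otimes V_\chi$ restricts to the regular representation of $U/Z$. By (4),
$$\mathrm{Sw}\Big(\bigoplus_\chi V_\chi\otimes V_\chi\Big)=N^2-1-dh=(r-1)d.\tag{6}$$

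The image of $I^{>1}$ in $U/Z$ is an $\mathbb F_r$-subspace. If it were everything, the conductor in (6) would exceed $(r-1)(r^2-1)$, which is too large.

Suppose it is a line. Then $C=\mathbb F_r^*$, and $(r-1)(r^2-r)$ of the slopes in (6) exceed 1. The 2-group $P$ acts $\mathbb F_r$-linearly, hence trivially, on the quotient of $U/Z$ by this line. So the other $(r-1)^2$ nontrivial $U$-eigenlines are $P$-stable. They form $r-1$ wild representations of $I$, each of conductor at least 1. The total exceeds $(r-1)d$, again contradicting (6).

Thus $I^{>1}$ maps into $Z$. Commutators of $I^1$ with wild inertia lie in $I^{>1}$ [Se, IV, Prop. 10], so $I^1$ acts trivially on $U/Z$. Suppose $G\not\subseteq\pm E$. The character with kernel $G\cap\pm E$ has slope 1. Some element of $I^1$ then induces an outer automorphism and acts on $U/Z$ as $x\mapsto cx^r$, a contradiction.

So $G\subseteq\pm E$. Translating $x$ twists $V$ by $\mathcal L_{ca}$, so we may assume $G=E$ and $P=U$. After scaling $x$ and dropping the linear term,
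$$g=x^d+\sum_{3\le e<d}c_ex^e.$$
We will show that all these $c_e$ vanish.

### Step 2. A curve with tame cohomology

Let $\mathcal H$ be the sheaf on the $u$-line with stalks $H^1_c(\mathbb A^1,\mathcal L_{g(x)+g(x+u)})$. Away from $u=0$ it is the Fourier transform of $V\otimes V$. The part of $V\otimes V$ with slopes greater than 1 has rank $Nh$ and conductor $dh$. By stationary phase [La], $\mathcal H$ has generic rank $h$ and $\mathrm{Sw}(\mathcal H)=dh$.

The $Z$-invariants of $V^{\otimes3}$ consist of $(r-1)h$ copies of the regular representation of $U/Z$. By (6), each contributes $d$ to the conductor. All other slopes are $d/N$. Thus
$$\mathrm{Sw}(V^{\otimes3})=\big(N^3-(r-1)hr^2\big)\frac dN+(r-1)hd=d(N^2-h).$$
Put $F=g(x)+g(x+u)+g(u)$. By (3), $\chi_c(\mathbb A^2,\mathcal L_F)=N^2-dh$. By Künneth, $\chi_c(\mathbb A^2,\mathcal L_{g(x)+g(x+u)})=N^2$. The Euler characteristic formula on the $u$-line identifies the difference $-dh$ with $\mathrm{Sw}(\mathcal H\otimes\mathcal L_g)-\mathrm{Sw}(\mathcal H)$. Therefore
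$$\mathrm{Sw}(\mathcal H\otimes\mathcal L_g)=0.$$

This says that the curve $\mathcal C:Y^2+Y=F(x)$ over $\mathbb F((1/u))$ has tame $H^1$. Its genus is $h/2\ge4$. By Grothendieck's criterion and [DM], it has stable reduction over a finite tame extension $K$.

Let $\deg$ be minus the valuation on $\overline K$, with $\deg u=1$. Write $O(\kappa)$ for an element of degree at most $\kappa$. Since $K$ is tame, nonzero elements of $K$ have degree in $\mathbb Z_{(2)}$, the ring of fractions with odd denominator.

### Step 3. Points on the curve

For an exponent $e$ of $g$, let $2^{v(e)}$ be the exact power of 2 dividing $e-1$. Put $c_d=1$ and
$$\kappa=\max_e\frac e{1+2^{v(e)}},\qquad R(x)=\sum_e\ \sum_{2^i\text{ a digit of }e}\big(c_ex^{e-2^i}\big)^{2^{-i}}.$$
Then $R(x)$ is the coefficient of $t$ in the reduced form of $g(x+t)$.

**Claim.** *For each $w_0\in\mathbb F_r\setminus\mathbb F_2$ there is $(x,Y)\in\mathcal C(K)$ such that $x/u$ reduces to $w_0$ and $R(x)+R(x+u)=O(\kappa-1)$.*

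We locate a component of the stable model as in Lehr–Matignon [LM]. The expression $u^{-N}\big(R(uw)+R(uw+u)\big)$ is a polynomial in a 2-power root of $w$. It reduces to $w^N+(w+1)^N$, which vanishes at $w_0$. So $R(x_1)=R(x_1+u)$ for some $x_1\in\overline K$ with $x_1/u$ reducing to $w_0$.

The reduced form of $F(x_1+t)$ is nonzero and has no linear term. Let $\deg t\le\rho$ be the largest disc on which it is integral. If $j$ has weight at least 2, the exponent $e$ contributes to the coefficient of $t^j$ only if $j\ge1+2^{v(e)}$. Its contribution has degree at most $e-j\le(\kappa-1)j$. Hence $\rho\ge1-\kappa$.

We also have $\rho<0$. Indeed, by the identity
$$\theta_d(w)=\frac{(w^r+w)^{r+1}}{(w^2+w)^r},\qquad\text{where }\theta_e(w)=w^e+(w+1)^e+1,\tag{7}$$
the reduced coefficient of $t^{r+1}$ has degree $d-r-1>0$.

Over this disc, $\mathcal C$ reduces to an Artin–Schreier curve of positive genus. That curve must appear as a component of the stable model. Lift a general point of the component to $(x,Y)\in\mathcal C(K)$. Then $\deg(x+x_1)\le\rho$. So the reduced form of $F(x+t)$ is integral on the same disc, and its linear coefficient has degree at most $-\rho\le\kappa-1$. This proves the claim.

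### Step 4. Eliminating the lower terms

Take such a point. Write $y=x+u=\zeta x(1+\varepsilon)$, where $\zeta=1+1/w_0$ and $\eta=-\deg\varepsilon\in(0,\infty]$. Any $\zeta\in\mathbb F_r\setminus\mathbb F_2$ can be arranged. Multiply the estimate of the claim by $u$. Digits above $2^{v(e)}$ contribute $O(\kappa)$, so
$$u\big(g'(x)+g'(y)\big)+\sum_eu\Big(c_e\big(x^{e-2^{v(e)}}+y^{e-2^{v(e)}}\big)\Big)^{2^{-v(e)}}=O(\kappa).\tag{8}$$

Let $e$ be the unique exponent maximizing $e/2^{v(e)}$, and put $v=v(e)$. Let $\zeta$ generate $\mathbb F_r^*$. The number $e/2^v$ exceeds $\kappa$ and is not in $\mathbb Z_{(2)}$, while the first term of (8) lies in $K$. So the sum cannot have degree $e/2^v$, which forces $\zeta^{e-2^v}=1$.

Every exponent $e'>e$ has $v(e')>v$. These exponents contribute a $2^{v+1}$-th power in $K$ to $g'(x)+g'(y)$, and such a power cannot have degree $e-1$. If $\zeta^{e-1}\ne1$, the first term of (8) would therefore have degree at least $e$, which is impossible. So $\zeta^{2^v-1}=1$ and $k\mid v$. If $e<d$, then $v<v(d)=k$. Hence $e=d$.

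Now write any other exponent as $e=1+2^vj$ with $j$ odd. From $e<d$ and $e/2^v<d/r$ we get $j\le r-3$. Consequently
$$r-1\nmid e-1,\qquad e/2^v<r-2<d/(r+1).$$
So $\kappa=d/(r+1)$, and all terms of the sum in (8) with $e\neq d$ are $O(\kappa)$.

Suppose $g\ne x^d$, and let $e$ be its second largest exponent. Then (8) reads $T_1+T_2+T_3=O(\kappa)$, where:

- $T_1=u(x^N+y^N)\in K$ has degree $d-r\eta$;
- $T_2\in K$, the rest of the first term, has degree at most $e$, with equality if $\zeta$ generates $\mathbb F_r^*$;
- $T_3=u(x^{d-r}+y^{d-r})^{1/r}$ has degree $(d-\eta)/r$.

If $\eta\ge\kappa$, then $T_1$ and $T_3$ are $O(\kappa)$. If $\eta<\kappa$, then $\deg T_1>\deg T_3>\kappa$. This forces $\deg T_1=\deg T_2$ and $\deg T_3=\deg(T_1+T_2)$, so
$$d-r\eta=\deg T_2\le e,\qquad \eta\in1+r\mathbb Z_{(2)}.\tag{9}$$
In both cases $d-(r+1)\eta<e$.

By (7), the contribution $u^d\theta_d(x/u)$ to $F(x)$ has degree $d-(r+1)\eta$. So if $\theta_e(w_0)\ne0$, then $\deg F(x)=e$. But $F(x)=Y^2+Y$ with $Y\in K$, and such an element cannot have positive odd degree. Hence $\theta_e$ vanishes on all of $\mathbb F_r$. As $\deg\theta_e=e-1$, we get $e>r>\kappa$. Also $e\ne(r-1)^2$, because $\theta_{(r-1)^2}(w_0)=1$.

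Finally, let $\zeta$ be a generator again. Then $\deg T_2=e>\kappa$, so (9) applies. Thus $\eta=(d-e)/r$ is an integer between 1 and $r-2$ that is congruent to 1 modulo $r$. So $e=d-r=(r-1)^2$, a contradiction. This proves Proposition 8. ∎

## 6. From the components to the function

**Proposition 9.** *Let $f\in\mathbb F_q[x]$ and $d=N+1=r^2-r+1$, with $r=2^k\ge4$. Suppose that for infinitely many $b\in\mathbb F$ we have $g_b\sim A_b^d$, where $A_b$ is a separable additive polynomial of degree $2^s$ plus a constant. Then $f$ is of Kasami type.*

*Proof.* The hypothesis also holds for transcendental $b$. Write $A=A_b$ for such a $b$.

**The additive part is constant up to a scalar.** The coefficients of $A$ generate a function field in one variable over $\mathbb F$. Let $\delta$ be a nonzero $\mathbb F$-derivation of this field, so that $\delta A\ne0$.

Square each nonconstant term of $A^d$ repeatedly until its exponent lies in $(2^{s-1}d,2^sd]$, and collect terms. The result depends only on the $\equiv$-class of $A^d$. The only power of 2 in this range is $\Delta=2^{s-1}r^2$. So the coefficients of degree greater than $\Delta$ are additive functions of $b$.

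These functions parametrize a connected algebraic subgroup of dimension one in a vector group. Such a subgroup has the same tangent line at every point. Their $\delta$-derivatives are therefore proportional to a constant vector. Since $\delta$ kills squares, these derivatives are the coefficients of $A^N\delta A$ of degree greater than $\Delta$.

Let $A_1$ and $C_1$ be the monic multiples of $A$ and $\delta A$. Since $2^sN>\Delta$, the coefficients of $A_1^NC_1$ of degree greater than $\Delta$ lie in $\mathbb F$. Specialize the coefficients of $A_1,C_1$ to $\mathbb F$, obtaining $A_0,C_0$. Then
$$\deg_x\Big((A_1^N+A_0^N)C_1+A_0^N(C_1+C_0)\Big)\le\Delta.$$

Suppose $t=\deg_x(A_1+A_0)\ge1$. Then $t\le2^{s-1}$. The first summand has degree $2^s(N-r)+rt+\deg_xC_1$. As $r\ge4$ and $\deg_xC_1\le2^s$, this lies strictly between $\Delta$ and $2^sN$. The second summand is zero or has degree at least $2^sN$. This is a contradiction, so $A_1+A_0$ is constant in $x$.

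Hence there is a fixed monic separable additive $M\in\mathbb F[x]$ such that, for almost all $b\in\mathbb F$,
$$g_b\sim\lambda_b(M+\mu_b)^d,\qquad\lambda_b\ne0.$$

**The translation is constant.** Take three such values with $b_1+b_2+b_3=0$. By (1), $\sum\lambda_i(x+\mu_i)^d\sim0$. Reduction does not change the coefficients of $x^d$, $x^{d-r}$ and $x^{d-2r}$, so
$$\sum\lambda_i=\sum\lambda_i\mu_i^r=\sum\lambda_i\mu_i^{2r}=0.$$
By Vandermonde, two of the $\mu_i$ agree, and then all three do. So $\mu_b=\mu$ is constant for almost all $b$.

Put $e=2^sN+1$. By (1), $\lambda_b=\gamma_e(b)/M'(0)$. Define $L_1(y)=\sum_if_{2^ie}\,(y/M'(0))^{2^i}$. Then
$$b\big(f+L_1((M+\mu)^d)\big)\sim0$$
for almost all $b$. So $f+L_1((M+\mu)^d)$ is an additive polynomial plus a constant.

**Rationality.** The coefficient of $x^{d-r}$ in $(x+\mu)^d$ is $\mu^r$. With (1), this shows that $S(g_b)=\ker M$, and that $g_b$ determines $M$ and $\mu$. The $q$-Frobenius on coefficients sends $g_b$ to $g_{b^q}$, so it fixes $M$ and $\mu$. All the data are therefore defined over $\mathbb F_q$. ∎

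## 7. Proofs of the main results

**Proof of Theorem 1.** For almost all $b\in\mathbb F$, the polynomial $g_b$ is non-quadratic and split, by Lemma 4. Only finitely many pairs $(r,s)$ are compatible with $\deg f$. So by Propositions 8 and 9, the group $\mathrm{PSU}_3(r)$ occurs for only finitely many $b$. Proposition 7 thus applies to all $b$ outside a fixed finite set.

Let $X\subset\mathbb A^3$ be the surface $\Phi_f=0$. For $\mathbb F_Q\supseteq\mathbb F_q$, orthogonality of characters gives
$$\#X(\mathbb F_Q)=Q^2+Q\sum_{b\in\mathbb F_Q^*}M_4(g_b)\ge(4-o(1))Q^2.$$
Take $Q=q^m$ with $m$ a large prime. By Lang–Weil, $\#X(\mathbb F_Q)=(c+o(1))Q^2$, where $c$ counts the distinct absolutely irreducible factors of $\Phi_f$ over $\mathbb F_q$. So $c\ge4$, which gives the required factor.

This factor has degree $\nu\le D-3$, where $D=\deg f\ge7$. By [GL], it has at least
$$Q^2-(\nu-1)(\nu-2)Q^{3/2}-12(\nu+3)^4Q$$
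zeros over any $\mathbb F_Q\supseteq\mathbb F_q$. At most $3\nu Q$ of them have two equal coordinates. For $Q\ge16D^4$ the first number exceeds the second. So $\Phi_f$ has a zero with distinct coordinates, and $f$ is not APN. ∎

**Proof of Corollary 2.** If $f$ is not quadratic, it is of Kasami type by Theorem 1. A nonzero root of $L_2$ in $\mathbb F_{2^n}$ would give $f$ a constant derivative, so $L_2$ is bijective. If $L_1$ were not bijective, $f+L_3+c'$ would be an APN function with values in a hyperplane. It would then be a vectorial bent function from $n$ bits to $n-1$ bits, contradicting Nyberg's bound (see [Car]). So $f$ is EA-equivalent to $x^{4^k-2^k+1}$. ∎

**Proof of Corollary 3.** A quadratic APN function in even dimension has a bent component [Car]. An APN Kasami function has $\gcd(k,n)=1$, because it is the identity on $\mathbb F_{2^{\gcd(k,n)}}$. For even $n$ it then has a bent component [DD]. Having a bent component is invariant under EA-equivalence. But all components of a permutation are balanced, and bent functions are not. ∎
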